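\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\renewcommand\labelenumi{(\roman{enumi})}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\tor}{\mathfrak t}
\newcommand{\kk}{\mathfrak k}
\newcommand{\PP}{\mathrm P}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\JJ}{\mathcal J}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bG}{\mathbf G}

\begin{document}

\title[Weighted extremal almost K\"ahler metrics]{Existence of weighted extremal almost K\"ahler metrics and the Calabi conjecture on symplectic manifolds}
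\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the existence problem for weighted extremal almost K\"ahler metrics on a compact symplectic manifold with a Hamiltonian torus action. An invariant solution exists if and only if a Donaldson--Futaki functional is uniformly positive on the convex functions on the momentum polytope. In particular, every compact symplectic manifold carries an almost K\"ahler metric of constant Hermitian scalar curvature. We also prove that, in dimension at least four, every closed $2$-form representing $2\pi c_1$ is the Chern--Ricci form of a $C^0$-dense set of compatible almost complex structures.
\end{abstract}

\maketitle

\section{Introduction}

Lahdili \cite{L1} introduced the weighted extremal K\"ahler metrics, which include Calabi's extremal metrics, K\"ahler--Ricci solitons and extremal Sasaki metrics. In \cite{L2}, extending Berman--Berndtsson \cite{BB}, he showed that the weighted Mabuchi energy is convex. He deduced that these metrics are unique modulo automorphisms and that their existence implies weighted K-semistability. Existence has since been characterized by coercivity and by uniform stability; see \cite{CC,AJL,BJ,DZ,Tru,JP}.

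These results concern a fixed complex manifold. The equation itself, however, belongs to symplectic geometry. By Donaldson \cite{D1}, and by \cite{L1} in the weighted case, it describes the zeros of a momentum map on the space of all almost complex structures compatible with a symplectic form. The purpose of this paper is to decide when this momentum map has a zero.

Let $(X,\omega)$ be a compact connected symplectic manifold of dimension $2n\geq4$. Let $\T$ be a torus of dimension $\ell\geq0$, with Lie algebra $\tor$, acting effectively on $X$ with momentum map $m:X\to\tor^*$ and momentum polytope $\PP=m(X)$. We denote by $\JJ$ the space of smooth $\omega$-compatible almost complex structures, and by $\JJ^\T$ the subspace of invariant ones. Each $J\in\JJ$ defines an almost K\"ahler metric $g_J=\omega(\cdot,J\cdot)$ and a Chern connection $\nabla-\frac12J\nabla J$. The curvature of this connection on the anticanonical bundle is the \emph{Chern--Ricci form} $\rho_J$, a closed $2$-form representing $2\pi c_1(X,\omega)$. The \emph{Hermitian scalar curvature} is defined by $\Scal(J)\,\omega^{[n]}=2\rho_J\wedge\omega^{[n-1]}$, where $\omega^{[j]}=\omega^j/j!$.

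For a weight $v\in C^\infty(\PP,\R_{>0})$ and $J\in\JJ^\T$, the \emph{$v$-scalar curvature} is
\begin{equation}\label{scal}
\Scal_v(J):=v(m)\Scal(J)+2\Delta_J\big(v(m)\big)+\langle\Hess v(m),G_J\rangle .
\end{equation}
Here $\Delta_J$ is the non-negative Laplacian and $G_J:X\to S^2\tor^*$ is the restriction of $g_J$ to the fundamental vector fields. Integrals over $X$ will be taken with respect to $\omega^{[n]}$. For $f\in C^\infty(X)^\T$ and $h\in C^\infty(\PP)$ we put
\begin{equation}\label{fut}
\begin{split}
\BB_J(h)&:=\int_Xv(m)\langle\Hess h(m),G_J\rangle,\\
\FF_{v,f}(h)&:=\BB_J(h)+\int_Xh(m)\big(\Scal_v(J)-f\big).
\end{split}
\end{equation}
The functional $\FF_{v,f}$ does not depend on $J$ (Lemma~\ref{var}). On affine functions it is the weighted Futaki invariant. On a toric manifold it is the functional of Donaldson \cite{D2}, in the weighted form of \cite{L1}.

Given a second weight $w>0$, there is a unique affine function $\ell_{\rm ext}$ such that $\FF_{v,f}$ vanishes on affine functions for $f=(\ell_{\rm ext}w)(m)$. The metric $g_J$ is called \emph{$(v,w)$-extremal} if $\Scal_v(J)$ equals this $f$. For $v=w=1$ these are the extremal almost K\"ahler metrics studied by Lejmi \cite{Lej1}.

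To our knowledge, non-integrable solutions have so far been found only in special situations: on toric manifolds and related fibrations \cite{D2,Lej1,Leg}, in homogeneous settings \cite{DV,AP}, and by deformation or gluing from K\"ahler solutions \cite{Lej2,Ver}. Our main result covers every $(X,\omega,\T)$. Write $\|h\|:=\inf_a\int_X|h(m)-a(m)|$, where $a$ runs over the affine functions.

\begin{thm}\label{main}
Let $v\in C^\infty(\PP,\R_{>0})$ and $f\in C^\infty(X)^\T$. The following are equivalent.
\begin{enumerate}
\item There exists $J\in\JJ^\T$ with $\Scal_v(J)=f$.
\item There exists $c>0$ such that $\FF_{v,f}(h)\geq c\|h\|$ for all convex $h\in C^\infty(\PP)$.
\item For one, and hence any, $J\in\JJ^\T$ there exists $c>0$ such that $\FF_{v,f}(h)\geq c\,\BB_J(h)$ for all convex $h\in C^\infty(\PP)$.
\end{enumerate}
In particular, $(X,\omega)$ admits a $\T$-invariant $(v,w)$-extremal almost K\"ahler metric if and only if \textup{(ii)} holds for $f=(\ell_{\rm ext}w)(m)$.
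\end{thm}

This is a Yau--Tian--Donaldson correspondence in which the convex functions on $\PP$ are the only test configurations. In the unweighted toric case, the relation between almost K\"ahler solutions and stability was proposed by Donaldson \cite{D2} and established by Legendre \cite{Leg}, using the Chen--Cheng estimates. Our proof does not use these estimates. At the other extreme, when $\T$ is trivial, there is no obstruction at all.

\begin{cor}\label{const}
Let $f\in C^\infty(X)$ satisfy $\int_Xf=4\pi c_1(X,\omega)\cdot[\omega]^{n-1}/(n-1)!$. Then the set of $J\in\JJ$ with $\Scal(J)=f$ is $C^0$-dense in $\JJ$. In particular, $(X,\omega)$ admits a compatible metric of constant Hermitian scalar curvature.
\end{cor}

For circle actions the criterion involves a single function of one variable.

\begin{cor}\label{circle}
Let $\T=S^1$ and $\PP=[a,b]$, and suppose that $\FF_{v,f}$ vanishes on affine functions. Then $\FF_{v,f}(h)=\int_a^bh''\Theta\,dx$ for a continuous function $\Theta$ on $(a,b)$. The equation $\Scal_v(J)=f$ has a solution in $\JJ^\T$ if and only if $\Theta>0$ on $(a,b)$.
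\end{cor}

The proof of Theorem~\ref{main} separates the directions along the fibres of $m$ from the directions of $\PP$. Along the fibres, we show that $\Scal_v$ can be changed at will. At a small scale $X$ looks flat, and the linearized equation is obstructed by the Euclidean Killing potentials. We remove this obstruction with small oscillating deformations which solve the linearized equation, and whose quadratic terms have moments of either sign. In the directions of $\PP$ the equation is linear in $G_J$, and the convex functions arise from the Hahn--Banach theorem.

Several ingredients come from Riemannian geometry. Localized scalar curvature deformations go back to Corvino \cite{Cor}. Quadratic terms were used to remove a cokernel by Czimek--Rodnianski \cite{CR} and Mao--Oh--Tao \cite{MOT} for the Einstein constraint equations; the latter also use solution operators of Bogovski\u{\i} type. The use of $L^p$-small errors follows Kazdan--Warner \cite{KW}.

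\bigskip
The same mechanism controls the whole Chern--Ricci form, and gives a symplectic counterpart of Yau's solution of the Calabi conjecture.

\begin{thm}\label{ricci}
Let $\rho$ be a closed $2$-form representing $2\pi c_1(X,\omega)$. Then there exists $J\in\JJ$ with $\rho_J=\rho$. The set of such $J$ is $C^0$-dense in $\JJ$.
\end{thm}

Taking $\rho=\lambda\omega$ settles the existence problem for the Hermite--Einstein, or Chern--Einstein, almost K\"ahler metrics considered in \cite{AD,Lej1,DV,AP}.

\begin{cor}\label{einstein}
If $2\pi c_1(X,\omega)=\lambda[\omega]$ with $\lambda\in\R$, then there exists $J\in\JJ$ with $\rho_J=\lambda\omega$.
\end{cor}

The proof of Theorem~\ref{ricci} inserts many small copies of one local model, as in Lohkamp's construction of negative Ricci curvature \cite{Loh}. Almost K\"ahler versions of his method were used for the Riemannian scalar curvature by Kim--Sung \cite{KS}.

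Notice that the structures we construct are in general not integrable, and that the uniqueness theorem of \cite{L2} does not extend to them. Indeed, the diameter of $g_J$ is a non-constant $C^0$-continuous function on the connected space $\JJ$. So, by density, the solutions in Corollaries~\ref{const} and~\ref{einstein} form infinitely many isometry classes.

\section{The weighted scalar curvature on $\JJ^\T$}

Let $J\in\JJ$ and $g=g_J$. Denote by $E_J$ the bundle of symmetric $2$-tensors $A$ with $A(J\cdot,J\cdot)=-A$, and by $A\mapsto A^-$ the projection onto $E_J$. The formula $\bJ A:=A(J\cdot,\cdot)$ defines an orthogonal complex structure on $E_J$. Every compatible metric can be written uniquely as $g(e^A\cdot,\cdot)$ for a section $A$ of $E_J$, and we denote by $J_A$ the corresponding element of $\JJ$. In particular $\JJ^\T$ is path connected.

The Hamiltonian vector field $Z_h=J\operatorname{grad}h$ of a function $h$ does not depend on $J$, and our sign convention is $Z_{\langle m,\xi\rangle}=\xi$ for $\xi\in\tor$. For a vector field $Y$ we put
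\[
D_JY:=\tfrac12\bJ(\LL_Yg)^-,\qquad \DD_Jh:=D_JZ_h .
\]
Since $Z_h$ preserves $\omega$, the tensor $\LL_{Z_h}g$ is a section of $E_J$. Thus $\DD_Jh=0$ if and only if $Z_h$ is Killing. If $J$ is parallel, then $\DD_Jh=(\nabla^2h)^-$. The Leibniz rule for the Lie derivative gives
\begin{equation}\label{leib}
\langle D_J(uY)-uD_JY,A\rangle=-A(Z_u,Y),\qquad A\in E_J,
\end{equation}
so $D_J$ and $\DD_J$ have injective symbols.

We use Mohsen's formula for the variation of the Chern--Ricci form (see \cite[Ch.~9]{Gau} or \cite{GST}). Along any smooth path in $\JJ$,
\begin{equation}\label{mohsen}
\dot\rho=d\dot\theta,\qquad\text{where}\quad\dot\theta:=\tfrac12\delta(\bJ\dot g)=-\tfrac12D_J^*\dot g
\end{equation}
and $\delta$ is the formal adjoint of the Levi-Civita connection. The next lemma contains the momentum map property of \cite{D1,L1}.

\begin{lem}\label{var}
Along any smooth path in $\JJ^\T$, and for any $h\in C^\infty(X)^\T$,
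\begin{equation}\label{mom}
\frac{d}{dt}\int_Xh\,\Scal_v(J)=\int_Xv(m)\langle\DD_Jh,\dot g\rangle .
\end{equation}
Consequently $\FF_{v,f}$ does not depend on $J$.
\end{lem}

\begin{proof}
By \eqref{mohsen} and Stokes' formula, the derivative of $\int_Xh\,\Scal(J)$ is $-2\int_X\dot\theta(Z_h)=\int_X\langle\DD_Jh,\dot g\rangle$. The fundamental vector fields are Killing, so \eqref{leib} gives
\begin{equation}\label{hess}
\langle\DD_J(u(m)),\dot g\rangle=-\langle\Hess u(m),\dot G\rangle,\qquad u\in C^\infty(\PP).
\end{equation}
Writing $v$ for $v(m)$, we obtain
\[
\langle\DD_J(vh),\dot g\rangle=v\langle\DD_Jh,\dot g\rangle-2\dot g(Z_v,Z_h)-h\langle\Hess v,\dot G\rangle .
\]
Since $\int_Xh\Delta_Jv=\int_Xg(Z_v,Z_h)$, the last two terms cancel against the variations of the last two terms of \eqref{scal}. This proves \eqref{mom}. Applying \eqref{mom} and \eqref{hess} to a function of $m$ gives the last claim.
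\end{proof}

We fix $p>2n$, so that $W^{2,p}\subset C^1$, and denote by $q$ the conjugate exponent. Let $\Aff$ be the space of affine functions of $m$, and let $\mathcal V\subset C^\infty(X)^\T$ be its $L^2$-orthogonal complement. We call $J\in\JJ^\T$ \emph{non-degenerate} if every invariant function $h$ with $\DD_Jh=0$ lies in $\Aff$.

\begin{lem}\label{open}
Let $J$ be non-degenerate and $c\in(0,1)$. There exists $\varepsilon>0$ such that, for every $e\in\mathcal V$ with $\|e\|_{L^p}<\varepsilon$, there is $J'\in\JJ^\T$ with $\Scal_v(J')=\Scal_v(J)+e$ and $g_{J'}>(1-c)g_J$.
\end{lem}

\begin{proof}
Consider the map $u\mapsto\Scal_v(J_{\DD_Ju})-\Scal_v(J)$. By Lemma~\ref{var}, it is a smooth map from the $W^{4,p}$-closure of $\mathcal V$ to the $L^p$-closure of $\mathcal V$. Its differential at $0$ is the self-adjoint elliptic operator $\DD_J^*v(m)\DD_J$, which is an isomorphism by non-degeneracy. The inverse function theorem gives a small solution $u$. It satisfies a quasilinear elliptic equation of order four whose coefficients depend on the derivatives of $u$ of order at most three. These are H\"older continuous, so $u$ is smooth.
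\end{proof}

\section{Deformations along the fibres of the momentum map}

Let $X^0\subset X$ be the open dense set on which $\T$ acts freely, and put $k:=n-\ell$. An orbit in $X^0$ has an invariant neighbourhood with coordinates $(x,t,y)\in\R^\ell\times\T\times\C^k$ in which
\[
m=x,\qquad \omega=\sum_adx_a\wedge dt_a+\omega_{\C^k}.
\]
We first work in this model, assuming $k\geq1$. All objects are independent of $t$, and we regard them as defined on open subsets of $U:=\R^\ell\times\C^k$. Formula \eqref{mom} holds for variations with compact support in $U$. We fix a bounded convex open set $\Omega\subset U$.

\begin{prop}\label{local}
Let $\mathcal K$ be a compact set of constant $\omega$-compatible complex structures. For every $\varepsilon>0$ there exists $\kappa>0$ with the following property. Let $J$ and $v=v(x)$ be smooth near $\overline\Omega$, let $e\in C_c^\infty(\Omega)$ be orthogonal to $\Aff$, and assume that
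\[
\operatorname{dist}_{W^{2,p}(\Omega)}(J,\mathcal K)+\|v-1\|_{C^2(\Omega)}+\|e\|_{L^p}<\kappa .
\]
Then there is a smooth compatible $J'$, equal to $J$ outside $\Omega$, such that
\[
\Scal_v(J')=\Scal_v(J)+e,\qquad\|J'-J\|_{W^{2,p}(\Omega)}<\varepsilon .
\]
Moreover, every $h\in C^\infty(\overline\Omega)$ with $\DD_{J'}h=0$ lies in $\Aff$.
\end{prop}

By compactness it is enough to treat the case $\mathcal K=\{J^c\}$. Choose a unitary basis for $J^c$ which extends an orthonormal basis of the span of the $\partial_{t_a}$. After this linear change of coordinates, $J^c$ is the standard structure, with complex coordinates $\zeta=(x+it,y)$. We write $E$, $\bJ$ and $\DD$ for the objects attached to $J^c$, and put $L:=\DD^*=\delta\delta$.

Let $\kk$ be the space of real polynomials in $y,\bar y$ of bidegree at most $(1,1)$ and without constant term.

\begin{lem}\label{inverse}
We have $\ker\DD=\Aff\oplus\kk$. There is a pseudodifferential operator $R$ on $U$, of order $-2$ and with compactly supported kernel, which preserves the property of being supported in $\overline\Omega$, and such that $LRu=u$ whenever $u$ is supported in $\overline\Omega$ and orthogonal to $\ker\DD$.
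\end{lem}

\begin{proof}
A derivative of order three in $\zeta,\bar\zeta$ contains two holomorphic or two antiholomorphic indices. For real $h$ we thus have $\nabla^3h=\Xi(\nabla\DD h)$, with a constant linear map $\Xi$. So $\ker\DD$ consists of the polynomials of degree at most two on $U$ whose Hessian on $\R^{2n}$ is $J^c$-invariant. This gives the first claim.

The Bogovski\u{\i} operator $\mathfrak B$ of $\Omega$ is a pseudodifferential operator of order $-1$ which preserves supports in $\overline\Omega$. It satisfies $\Div\mathfrak Bu=u$ for every $u$ of mean zero supported in $\overline\Omega$; see \cite{CM}. Cutting off away from $\overline\Omega$, we make its kernel compactly supported.

Suppose first that $u$ is orthogonal to all polynomials of degree at most two. Then the components of $\mathfrak Bu$ have mean zero, and so do those of the symmetrization of $\mathfrak B\mathfrak Bu$. A third application of $\mathfrak B$ gives $u=(\nabla^3)^*W$, where $W$ depends on $u$ through an operator of order $-3$. Hence $u=L(\nabla^*\Xi^*W)$.

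If $u$ is only orthogonal to $\ker\DD$, its moments against polynomials $h$ of degree at most two depend only on the constant tensor $\DD h$. We can therefore cancel them by subtracting $L(\chi B)$, where $\chi\in C_c^\infty(\Omega)$ is fixed and the constant tensor $B$ depends linearly on these moments. This adds a smoothing term to $R$.
\end{proof}

For a section $A$ of $E$ supported in $\overline\Omega$, define $Q(A)\in\kk^*$ by
\[
Q(A)(h):=\frac14\int_U\langle\bJ\LL_{Z_h}A,A\rangle .
\]
For $h\in\kk$, the field $Z_h$ preserves the flat metric. Integrating \eqref{mom} along the path $J^c_{sA}$, $s\in[0,1]$, we get
\begin{equation}\label{quad}
\int_Uh\,\Scal(J^c_A)=Q(A)(h)+O\big(\|A\|^3_{W^{2,p}}\big),\qquad h\in\kk .
\end{equation}
The next lemma is the point at which the hypothesis $n\geq2$ enters.

\begin{lem}\label{waves}
There are $A_1,\dots,A_N\in C_c^\infty(\Omega,E)$ with pairwise disjoint supports such that $LA_j=0$ for all $j$, and such that every element of $\kk^*$ is a non-negative combination of the $Q(A_j)$.
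\end{lem}

\begin{proof}
Write $A=\operatorname{Re}\sum a_{ij}\,d\zeta_i\,d\zeta_j$. Then $\bJ$ multiplies $(a_{ij})$ by $\sqrt{-1}$, and $LA$ is a multiple of $\operatorname{Re}\sum\partial_{\bar i}\partial_{\bar j}a_{ij}$.

Let $\varphi\neq0$ be a real linear function of $y$, and number the coordinates $\zeta_i$ so that $\partial_{\bar1}\varphi\neq0$. For $\chi\in C_c^\infty(\Omega,\R)$ and $\lambda>0$ put $\psi=\chi e^{\sqrt{-1}\lambda\varphi}$ and
\[
a_{11}=\partial_{\bar2}^2\psi,\qquad a_{22}=\partial_{\bar1}^2\psi,\qquad a_{12}=a_{21}=-\partial_{\bar1}\partial_{\bar2}\psi,
\]
all other entries being zero. Then $LA=0$. As $\lambda\to\infty$ we have $a=\lambda^2e^{\sqrt{-1}\lambda\varphi}\big(\chi a^0+O(\lambda^{-1})\big)$, where $a^0$ is a non-zero constant matrix. It follows that $\bJ\LL_{Z_h}A=-\lambda\,d\varphi(Z_h)A+O(\lambda^2)$, and
\[
Q(A)(h)=C\lambda^5\int_U\chi^2\,dh(Z_\varphi)+O(\lambda^4),\qquad C>0 .
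\]
The constant field $Z_\varphi$ can be any non-zero vector of $\C^k$. So, up to a positive factor, $Q(A)$ can be made arbitrarily close to any functional $h\mapsto dh_z(Z)$ with $z\in\Omega$ and $Z\in\C^k\setminus\{0\}$, with $A$ supported arbitrarily close to $z$.

These functionals span $\kk^*$, and their set is stable under change of sign. Hence finitely many of them generate $\kk^*$ as a convex cone. This last property is stable under small perturbations. We may therefore take their base points distinct, and then replace them by the $Q(A_j)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
Let $\mathcal X$ be the space of $W^{2,p}$ sections of $E$ over $U$ supported in $\overline\Omega$. Let $\mathcal Y$ be the space of $L^p$ functions supported in $\overline\Omega$ and orthogonal to $\Aff$, and let $\mathcal Y_0\subset\mathcal Y$ be the subspace orthogonal to $\kk$. We fix a continuous projection $\Pi:\mathcal Y\to\mathcal Y_0$. Write $J=J^c_B$ and put
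\[
\Phi(A):=\Scal_v(J^c_{B+A})-\Scal_v(J^c_B),\qquad A\in\mathcal X .
\]
By \eqref{mom}, $\Phi$ takes values in $\mathcal Y$. It depends smoothly on $A$ and on $(B,v)\in W^{2,p}\times C^2$. For $(B,v)=(0,1)$, its differential at $A=0$ is $L$. We regard $\sigma:=(B,v-1,e)$ as a small parameter, and look for a solution of $\Phi(A)=e$ of the form
\[
A=\sum_js_jA_j+Ru,\qquad s\in\R^N,\quad u\in\mathcal Y_0 .
\]

By Lemma~\ref{inverse} and the implicit function theorem, the equation $\Pi(\Phi(A)-e)=0$ has a unique small solution $u=u(s,\sigma)$, and $u(s,0)=O(|s|^2)$. It remains to find a zero of the smooth $\kk^*$-valued function
\[
\phi(s,\sigma)(h):=\int_Uh\,(\Phi(A)-e),\qquad h\in\kk .
\]
The supports of the $A_j$ are disjoint, so \eqref{quad} gives
\[
\phi(s,0)=\sum_js_j^2\,Q(A_j)+O(|s|^3).
\]
By Lemma~\ref{waves}, the quadratic part vanishes at a point $s^*$ with all $s^*_j>0$, and its differential at $s^*$ is onto. As $\tau\to0$, the functions $s\mapsto\tau^{-2}\phi(\tau s,0)$ converge to the quadratic part in $C^1$ near $s^*$. Hence $\phi(\cdot,0)$ has regular zeros arbitrarily close to $0$.

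Fix such a zero, for which $A$ is as small as required. It persists as a regular zero of $\phi(\cdot,\sigma)$ when $\sigma$ is small, and this determines $\kappa$. We obtain a small $A\in\mathcal X$ with $\Phi(A)=e$, at which $d\Phi:\mathcal X\to\mathcal Y$ is onto.

We now show that $A$ is smooth. Since $LA=u$, we have
\[
A=\sum_js_jA_j+R\big(e-\mathcal N(A)\big),
\]
where
\[
\mathcal N(A):=\Phi(A)-LA=\alpha(\cdot,A)\nabla^2A+\beta(\cdot,A,\nabla A).
\]
The coefficients $\alpha,\beta$ are smooth, and may be cut off outside a small neighbourhood of $\overline\Omega$. Taking $\varepsilon$ and $\kappa$ small, we can assume that $\sup|\alpha(\cdot,A)|\cdot\|R\|_{L^p\to W^{2,p}}<\frac12$.

Suppose that $A\in W^{j,p}$ for some $j\geq2$. Let $T$ be a derivative of order $j-2$ followed by a difference quotient. The commutator $[T,R]$ has order $j-4$, uniformly in the step of the quotient. Since $A\in C^1\cap W^{j,p}$, Moser's inequalities show that $\mathcal N(A)\in W^{j-2,p}$ and that $T\mathcal N(A)-\alpha\nabla^2TA$ is bounded in $L^p$. Thus $TA+R(\alpha\nabla^2TA)$ is bounded in $W^{2,p}$. By the smallness of $\alpha$, so is $TA$. Hence $A\in W^{j+1,p}$, and by induction $A$ is smooth on $U$.

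We take $J'=J^c_{B+A}$. If $\DD_{J'}h=0$, then by \eqref{mom} the function $h$ is orthogonal to the image $\mathcal Y$ of $d\Phi$. So $h\in\Aff$.
\end{proof}

We return to $X$ and allow any $k\geq0$. Let $\mathcal Z_0$ be the space of functions $\Div Y$, where $Y$ is an invariant vector field with compact support in $X^0$ and $dm(Y)=0$, and the divergence is taken with respect to $\omega^{[n]}$.

\begin{prop}\label{fibre}
Let $J\in\JJ^\T$.
\begin{enumerate}
\item For every $e\in\mathcal Z_0$ there is $J'\in\JJ^\T$, arbitrarily $C^0$-close to $J$, such that $\Scal_v(J')=\Scal_v(J)+e$.
\item There is a non-degenerate $J'\in\JJ^\T$ with $\Scal_v(J')=\Scal_v(J)$.
\end{enumerate}
\end{prop}

\begin{proof}
If $k=0$, then $\mathcal Z_0=0$ and every $J$ is non-degenerate by \eqref{hess}. So we assume $k\geq1$.

(i) Using an invariant partition of unity and treating the pieces one after the other, we may assume that $e=\Div Y$ with $Y$ supported in one chart. Let $d=\dim U$. For $r>0$ consider the cubes $\Omega_j=r\big(j+(-1,1)^d\big)$, $j\in\mathbb Z^d$, which meet the support of $Y$. Take a subordinate partition of unity $(\chi_j)$ with $|d\chi_j|\leq C/r$. The functions $e_j:=\Div(\chi_jY)$ add up to $e$, are orthogonal to $\Aff$, and satisfy $|e_j|\leq C/r$.

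We identify $\Omega_j$ with $\Omega=(-1,1)^d$ by dilating the coordinates $(x,t,y)$ by $r^{-1}$ and replacing $\omega$ by $r^{-2}\omega$. We also divide $v$ by its value at the centre of the cube. Then $J$ becomes $O(r)$-close in $C^2$ to a constant structure in a fixed compact set $\mathcal K$, and $v$ becomes $1+O(r)$ in $C^2$. Scalar curvatures are multiplied by a factor comparable to $r^2$, so $e_j$ becomes $O(r)$.

According to the parities of the entries of $j$, the cubes fall into $M=2^d$ families of pairwise disjoint cubes. Each cube meets at most $M$ members of any one family. Let $\kappa(\varepsilon)$ be given by Proposition~\ref{local}. Choose $\varepsilon_M,\varepsilon_{M-1},\dots,\varepsilon_1$ successively, so small that
\[
M(\varepsilon_1+\dots+\varepsilon_{i-1})<\tfrac12\kappa(\varepsilon_i)\qquad\text{for all }i .
\]
Then choose $r$ so small that the $O(r)$ terms above contribute less than $\frac12\min_i\kappa(\varepsilon_i)$.

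At the $i$-th step we apply Proposition~\ref{local}, with $\varepsilon_i$ and $e_j$, on all the cubes of the $i$-th family. Its hypothesis holds for the structure produced by the preceding steps. After $M$ steps we obtain $J'$, and $\|J'-J\|_{C^0}\leq C\sum_i\varepsilon_i$.

(ii) Apply Proposition~\ref{local} with $e=0$ on a single small cube. If $h$ is invariant and $\DD_{J'}h=0$, then $h$ agrees with an element of $\Aff$ on this cube. A Killing field vanishing on an open set is zero, so $h\in\Aff$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{const}]
Take $\T$ trivial and $v=1$. Then $\mathcal Z_0$ consists of all functions of mean zero, so it contains $f-\Scal(J)$ for every $J\in\JJ$. Apply Proposition~\ref{fibre}(i).
\end{proof}

Let $\mathcal S:=\{\Scal_v(J):J\in\JJ^\T\}$. Let $\mathcal Z\supset\mathcal Z_0$ be the space of smooth invariant functions which are orthogonal to all functions of $m$.

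\begin{lem}\label{dual}
If $H\in L^q(X)^\T$ is orthogonal to $\mathcal Z_0$, then $H=h(m)$ almost everywhere, for some function $h$ on $\PP$. Moreover $\mathcal S+\mathcal Z=\mathcal S$.
\end{lem}

\begin{proof}
In each chart we have $\partial_yH=\partial_{\bar y}H=0$ in the sense of distributions. So, for almost every $x$, the function $H$ is essentially locally constant on $m^{-1}(x)\cap X^0$.

For a regular value $x$, the fibre $m^{-1}(x)$ is a connected manifold \cite{At}. Its non-free points lie in the fixed loci of finitely many non-trivial finite subgroups. These loci are invariant symplectic submanifolds of positive codimension, and $m$ restricts to a submersion on them along the fibre. They therefore meet the fibre in codimension at least two, and $m^{-1}(x)\cap X^0$ is connected. This proves the first claim.

By the Hahn--Banach theorem, it follows that $\mathcal Z_0$ is $L^p$-dense in $\mathcal Z$. Let $f\in\mathcal S$ and $e\in\mathcal Z$. By Proposition~\ref{fibre}(ii), we can write $f=\Scal_v(J)$ with $J$ non-degenerate. Choose $e_0\in\mathcal Z_0$ so close to $e$ in $L^p$ that Lemma~\ref{open} applies to $e-e_0$. Then $f+e-e_0\in\mathcal S$, and Proposition~\ref{fibre}(i) gives $f+e\in\mathcal S$.
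\end{proof}

\section{Proof of Theorem~\ref{main}}

For $\ell=0$ the theorem follows from Corollary~\ref{const}, so we assume $\ell\geq1$. We fix a non-degenerate $J_0\in\JJ^\T$, and write $G_0=G_{J_0}$ and $\BB=\BB_{J_0}$. Let $\PP^0$ be the interior of $\PP$.

The map $m$ is a submersion on $X^0$. For an invariant function $u$, we denote by $[u]$ the density of $m_*(u\,\omega^{[n]})$ obtained by integrating over the fibres of $m|_{X^0}$. We put $\bG:=[v(m)G_0]$.

\begin{lem}\label{density}
We have $m(X^0)=\PP^0$, and $\bG$ is continuous and positive definite on $\PP^0$. There are $C>0$ and $\tau_0<1$ such that
\[
\bG(x)\leq C\,\bG\big(\tau x+(1-\tau)z\big)\qquad\text{for all }x\in\PP^0,\ z\in\PP,\ \tau\in[\tau_0,1].
\]
\end{lem}

\begin{proof}
We use the local normal form of the action \cite{GS}. Let $o\in X$, and let $\T'$ be a subtorus complementary to the identity component of the stabilizer of $o$, with Lie algebra $\tor'$. Near the orbit of $o$, the manifold is a finite quotient of $\T'\times(\tor')^*\times\C^d$ with the product symplectic form, and
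\[
m=m(o)+\pi(\eta,s),\qquad\pi(\eta,s):=\eta+\sum_is_i\alpha_i .
\]
Here $\eta\in(\tor')^*$, the $\alpha_i$ are the isotropy weights, and $s_i$ is half the squared modulus of the $i$-th coordinate of $\C^d$.

The map $(\eta,s)$ sends $\omega^{[n]}$ to a multiple of Lebesgue measure on the cone $K=(\tor')^*\times\R_{\geq0}^d$. Points lying over the interior of $K$ belong to $X^0$. By the convexity theorem \cite{At,GS}, $\PP\subset m(o)+\pi(K)$. Finally, $v(m)G_0(\xi,\xi)$ is uniformly comparable to
\[
\gamma_{(\eta,s)}(\xi):=|\xi'|^2+\sum_is_i\,\alpha_i(\xi)^2,
\]
where $\xi'$ is the component of $\xi$ in $\tor'$.

For $x\in\PP^0$, the affine space $\pi^{-1}(x-m(o))$ meets the interior of $K$. Taking $o\in m^{-1}(x)$, we see that $x\in m(X^0)$, and so $\bG(x)>0$. It also follows that this affine space meets $\partial K$ in a null set. By dominated convergence, $[u]$ is continuous on $\PP^0$ for every continuous invariant $u$ supported in the chart. A partition of unity gives the continuity of $\bG$.

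Now cover $X$ by finitely many sets $\{|(\eta,s)|<r_o\}$, where each chart is defined on $\{|(\eta,s)|\leq2r_o\}$. For $z\in\PP$ choose $u_z\in K$ with $\pi(u_z)=z-m(o)$, bounded independently of $z$. For $\tau$ close to $1$, the map $u\mapsto u':=\tau u+(1-\tau)u_z$ sends $K\cap\{|u|<r_o\}$ into $K\cap\{|u|<2r_o\}$. It sends the fibre over $x$ into the fibre over $\tau x+(1-\tau)z$, it multiplies the measure on the fibres by a power of $\tau$, and $\gamma_{u'}\geq\tau\gamma_u$. Summing over the charts gives the inequality.
\end{proof}

If $h$ is a convex function on $\PP^0$, then $\Hess h$ is a non-negative matrix-valued measure. We extend $\BB$ by setting $\BB(h):=\int_{\PP^0}\langle\bG,\Hess h\rangle\in[0,\infty]$.

\begin{lem}\label{approx}
Let $h$ be convex on $\PP^0$, with $h(m)\in L^1(X)$ and $\BB(h)<\infty$. Then there are convex functions $h_\tau\in C^\infty(\PP)$ such that $h_\tau(m)\to h(m)$ in $L^1(X)$ and $\BB(h_\tau)\to\BB(h)$ as $\tau\to1$.
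\end{lem}

\begin{proof}
Let $\beta\in C_c^\infty(\PP^0)$ be a probability density. For $\tau<1$ put
\[
h_\tau(x):=\int h\big(\tau x+(1-\tau)z\big)\beta(z)\,dz .
\]
This function is smooth and convex near $\PP$. It is bounded below uniformly in $\tau$, it satisfies $h_\tau\leq h+C$, and it converges to $h$ on $\PP^0$. This gives the convergence in $L^1$.

Extending $\bG$ by zero and changing variables, we find
\[
\BB(h_\tau)=\tau^{2-\ell}\int_{\PP^0}\langle\bG_\tau,\Hess h\rangle,\qquad
\bG_\tau(x):=\int\bG\Big(\frac{x-(1-\tau)z}{\tau}\Big)\beta(z)\,dz .
\]
By Lemma~\ref{density}, $\bG_\tau\leq C\bG$ and $\bG_\tau\to\bG$ at every point of $\PP^0$. We conclude by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Any two compatible metrics are comparable, so (iii) does not depend on $J$. Each of (ii) and (iii) implies that $\FF_{v,f}$ vanishes on affine functions, which means that
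\[
e:=f-\Scal_v(J_0)\in\mathcal V .
\]

(i)$\Rightarrow$(ii). By Proposition~\ref{fibre}(ii) and Lemma~\ref{open}, there is $\varepsilon>0$ such that $f+e'\in\mathcal S$ for all $e'\in\mathcal V$ with $\|e'\|_{L^p}<\varepsilon$. If $f+e'=\Scal_v(J')$ and $h$ is convex, then
\[
\FF_{v,f}(h)-\int_Xh(m)e'=\FF_{v,f+e'}(h)=\BB_{J'}(h)\geq0 .
\]
Taking the supremum over $e'$ gives $\FF_{v,f}(h)\geq\varepsilon\operatorname{dist}_{L^q}(h(m),\Aff)\geq c\|h\|$.

(ii)$\Rightarrow$(iii). Since $e\in\mathcal V$, we have
\[
\BB(h)=\FF_{v,f}(h)+\int_Xh(m)e\leq\FF_{v,f}(h)+\|e\|_{L^\infty}\|h\|\leq C\FF_{v,f}(h).
\]

(iii)$\Rightarrow$(i). We may assume that $c<1$. The hypothesis then reads
\begin{equation}\label{hyp}
\int_Xh(m)\,e\leq(1-c)\,\BB(h)\qquad\text{for all convex }h\in C^\infty(\PP).
\end{equation}
Let $\varepsilon$ be given by Lemma~\ref{open} for $J_0$ and $c$. Let $\mathcal G$ be the convex set of smooth invariant maps $\Gamma:X^0\to S^2\tor^*$ with compact support such that $\Gamma\geq-(1-c)G_0$.

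Choose invariant vector fields $Y_a$ on $X^0$ with $dm_b(Y_a)=\delta_{ab}$. Put $\Lambda\Gamma:=-\sum_{a,b}Y_a^*Y_b^*\big(v(m)\Gamma_{ab}\big)$, where $*$ denotes the formal adjoint. Then $\Lambda\Gamma\in\mathcal V$, and
\begin{equation}\label{lambda}
\int_Xh(m)\,\Lambda\Gamma=-\int_{\PP^0}\langle[v(m)\Gamma],\Hess h\rangle
\end{equation}
for every $h\in L^1_{\rm loc}(\PP^0)$, in the sense of distributions. Consider
\[
\mathcal C:=\{e_1\in\mathcal V:\|e_1\|_{L^p}<\varepsilon\}+\Lambda(\mathcal G)+\mathcal Z .
\]
This is a convex open subset of the normed space $(\mathcal V,\|\cdot\|_{L^p})$.

We claim that $\Scal_v(J_0)+\mathcal C\subset\mathcal S$. Let $e_1+\Lambda\Gamma+e_2\in\mathcal C$. Lemma~\ref{open} gives $J_1$ with $\Scal_v(J_1)=\Scal_v(J_0)+e_1$ and $G_{J_1}+\Gamma>0$ on $X^0$.

On $X^0$, split the tangent bundle $g_{J_1}$-orthogonally as $\tor\oplus J_1\tor\oplus\mathcal H$. Replace the metric on $\tor$ by $G_{J_1}+\Gamma$, and the metric on $J_1\tor$ by the metric dual to it with respect to $\omega$. Keep the splitting orthogonal, and keep the metric on $\mathcal H$. This defines $J_2\in\JJ^\T$, equal to $J_1$ outside the support of $\Gamma$, with $G_{J_2}=G_{J_1}+\Gamma$.

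Since \eqref{fut} is independent of $J$, formula \eqref{lambda} shows that $\Scal_v(J_2)-\Scal_v(J_1)-\Lambda\Gamma\in\mathcal Z$. The claim now follows from Lemma~\ref{dual}.

It remains to prove that $e\in\mathcal C$. If not, the Hahn--Banach theorem gives $H\in L^q(X)^\T$, not orthogonal to $\mathcal V$, such that $\int_XHe'\leq\int_XHe$ for all $e'\in\mathcal C$. Then $H$ is orthogonal to the vector space $\mathcal Z$, so $H=h(m)$ by Lemma~\ref{dual}. Moreover, there is $\varepsilon'>0$ such that
\begin{equation}\label{sep}
\varepsilon'-\int_{\PP^0}\langle[v(m)\Gamma],\Hess h\rangle\leq\int_Xh(m)\,e\qquad\text{for all }\Gamma\in\mathcal G .
\end{equation}
The set $\mathcal G$ contains the cone of all $\Gamma\geq0$. Since $m:X^0\to\PP^0$ is a surjective submersion, every non-negative matrix-valued test function on $\PP^0$ has the form $[v(m)\Gamma]$ with $\Gamma\geq0$. So \eqref{sep} forces $\Hess h\geq0$, and $h$ agrees almost everywhere with a convex function.

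Now take $\Gamma=-(1-c)\chi G_0$, where $\chi$ runs through invariant cut-off functions increasing to $1$ on $X^0$. By monotone convergence,
\[
\varepsilon'+(1-c)\,\BB(h)\leq\int_Xh(m)\,e .
\]
In particular $\BB(h)<\infty$. By Lemma~\ref{approx}, the inequality \eqref{hyp} also holds for this $h$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{circle}]
Up to an affine function, $h(m)=\int_a^bh''(x)(m-x)_+\,dx$. Since $e\in\mathcal V$, we obtain the formula for $\FF_{v,f}$ with
\[
\Theta(x)=\bG(x)-\int_X(m-x)_+\,e=\bG(x)-\int_X(x-m)_+\,e .
\]
This function is continuous on $(a,b)$ by Lemma~\ref{density}. Condition (iii) of Theorem~\ref{main} says that $\Theta\geq c\,\bG$ for some $c>0$.

Let $2j$ be the codimension of $m^{-1}(b)$. By the normal form, as $x\to b$ the function $\bG(x)$ is comparable to $(b-x)^j$, while $\int_X(m-x)_+=O((b-x)^{j+1})$. So $\Theta/\bG\to1$ at $b$, and likewise at $a$. Hence (iii) holds if and only if $\Theta>0$ on $(a,b)$.
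\end{proof}

\section{Prescribing the Chern--Ricci form}

In this section we prove Theorem~\ref{ricci}. No torus action on $X$ is assumed. By \eqref{mohsen}, the local cokernel of the linearized equation now contains all holomorphic vector fields of $\C^n$, so the finite dimensional reduction of Section~3 is not available. We construct instead an approximate solution at which $D_J^*D_J$ has a uniform spectral gap.

\begin{lem}\label{model}
There is a smooth family $g_s=g_{\rm st}(e^{A_s}\cdot,\cdot)$, $0\leq s\leq s_0$, of compatible metrics on $\C^n$, with $A_0=0$ and all $A_s$ supported in a fixed compact subset of the unit ball, along which $\dot\theta=0$. The tensor $A:=\frac{d}{ds}\big|_{s=0}A_s$ is non-zero and satisfies $\delta A=0$.
\end{lem}

\begin{proof}
We use action-angle coordinates $(x,t)$ on $(\C^*)^n$, with $x_i=|z_i|^2/2$. Let $\psi\neq0$ be a smooth function with compact support in $\{x_i>0,\ \sum2x_i<1\}$. Let $K$ be the symmetric matrix with
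\[
K_{11}=\psi_{,22},\qquad K_{22}=\psi_{,11},\qquad K_{12}=K_{21}=-\psi_{,12},
\]
and all other entries zero. Then $\sum_iK_{ij,i}=0$. We put
\[
g_s:=\sum(H_s^{-1})_{ij}\,dx_i\,dx_j+\sum(H_s)_{ij}\,dt_i\,dt_j,\qquad H_s:=\operatorname{diag}(2x_i)+sK .
\]
The form $\dot\theta$ is invariant under translations in $t$. The reflection $t\mapsto-t$ preserves $g_s$ and reverses the almost complex structure, so it reverses $\dot\theta$. Hence $\dot\theta$ has no $dx_i$-components.

For a test function $u(x)$, formulas \eqref{mohsen} and \eqref{leib} give
\[
2\int u\,\dot\theta(\partial_{t_j})=\int\dot g(Z_u,\partial_{t_j})=\int\sum_iu_{,i}K_{ij}=0 .
\]
Thus $\dot\theta=0$. At $s=0$ this says that $(\delta A)\circ J_{\rm st}=\delta(\bJ A)=0$.
\end{proof}

Fix $J_0\in\JJ$, and let $s>0$ and $0<r\leq s^2$ be small. We replace $\omega$ by $r^{-2}\omega$, which changes neither $\JJ$ nor the forms $\rho_J$ and $\dot\theta$. From now on, distances, norms and $\nabla$ refer to the rescaled metric of $J_0$. Constants $C$ are independent of $r$ and $s$, and constants $C_s$ are independent of $r$.

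Choose a maximal $3$-separated subset $\{p_j\}$ of $X$. From a finite Darboux atlas and linear changes of coordinates, we obtain symplectic embeddings $\varphi_j:B_{10}\to X$ of the Euclidean ball of radius $10$, centred at $p_j$, such that
\[
\varphi_j^*J_0=(J_{\rm st})_{F_j},\qquad F_j=O(r)\ \text{ in every }C^l\text{ norm, uniformly in }j .
\]
The sets $\varphi_j(B_1)$ are disjoint, and the sets $\varphi_j(B_4)$ cover $X$ with bounded multiplicity. We define $J_1\in\JJ$ by $\varphi_j^*J_1=(J_{\rm st})_{F_j+A_s}$ on $B_1$, and by $J_1=J_0$ outside the $\varphi_j(B_1)$. Then $J_1-J_0=O(s)$ in every $C^l$ norm. Write $D=D_{J_1}$, and fix $\alpha\in(0,1)$.

\begin{lem}\label{error}
We have $\rho-\rho_{J_1}=d\eta$ for a smooth $1$-form $\eta$ with $\|\eta\|_{C^{0,\alpha}}\leq Cr$.
\end{lem}

\begin{proof}
We have $\rho-\rho_{J_0}=d\eta_0$ for a fixed $1$-form $\eta_0$, whose $C^1$ norm in the rescaled metric is $O(r)$. Join $J_0$ to $J_1$ by the path obtained by increasing the parameter from $0$ to $s$. Along this path $\dot\theta$ is supported in the balls $\varphi_j(B_1)$. There it differs by $O(r)$ in $C^1$ from the corresponding form of the model, which is zero. Integrating \eqref{mohsen} gives the result.
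\end{proof}

\begin{lem}\label{gap}
If $s$ is small enough, then $s\|Y\|_{L^2}\leq C\|DY\|_{L^2}$ for all vector fields $Y$ of class $W^{1,2}$.
\end{lem}

\begin{proof}
After rescaling, the elliptic estimate for $D_{J_0}$ on $(X,\omega)$ reads $\|\nabla Y\|_{L^2}\leq C(\|D_{J_0}Y\|_{L^2}+r\|Y\|_{L^2})$. The coefficients of $D-D_{J_0}$ are $O(s)$. For small $s$ we therefore have
\begin{equation}\label{garding}
\|\nabla Y\|_{L^2}\leq C\big(\|DY\|_{L^2}+s\|Y\|_{L^2}\big).
\end{equation}

In the chart $\varphi_j$, write $Y=c+Y'$, where the constant vector $c$ is the mean of $Y$ over $B_4$. By Poincar\'e's inequality,
\[
\|Y'\|_{W^{1,2}(B_4)}\leq C\big(\|\nabla Y\|_{L^2(B_4)}+r\|Y\|_{L^2(B_4)}\big).
\]
Let $D_{\rm st}$ be the flat operator. The coefficients of $D-D_{\rm st}$ are $O(s)$, and $D_{\rm st}c=0$. Since $r\leq s^2$, we also have $Dc=\frac s2\bJ\partial_cA+O(s^2)|c|$. Thus
\[
DY=D_{\rm st}Y+\tfrac s2\bJ\partial_cA+O(s^2)|c|+O(s)\big(|Y'|+|\partial Y'|\big).
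\]
We pair this identity with the compactly supported tensor $\bJ\partial_cA$, using the Euclidean metric. The term $D_{\rm st}Y$ contributes zero, because $\delta\partial_cA=0$. As $A$ is non-zero and has compact support, $\|\partial_cA\|_{L^2}\geq C^{-1}|c|$. We obtain
\[
s|c|\leq C\big(\|DY\|_{L^2(B_4)}+s\|Y'\|_{W^{1,2}(B_4)}+s^2|c|\big),
\]
and hence
\[
s\|Y\|_{L^2(B_4)}\leq C\big(\|DY\|_{L^2(B_4)}+s\|\nabla Y\|_{L^2(B_4)}+s^2\|Y\|_{L^2(B_4)}\big).
\]
Squaring, summing over $j$ and using \eqref{garding} gives $s\|Y\|_{L^2}\leq C\|DY\|_{L^2}+Cs^2\|Y\|_{L^2}$. For small $s$ the last term is absorbed by the left hand side.
\end{proof}

\begin{lem}\label{holder}
For such $s$, the operator $D^*D:C^{2,\alpha}\to C^{0,\alpha}$ is invertible, and its inverse has norm at most $C_s$.
\end{lem}

\begin{proof}
The operator is elliptic and self-adjoint, and it is injective by Lemma~\ref{gap}. So it is invertible.

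Let $D^*DY=W$. For $o\in X$ and $b>0$, put $\varrho=e^{-b\operatorname{dist}(o,\cdot)}$. Writing $D(\varrho Y)=\varrho DY+SY$, we have $|SY|\leq Cb\varrho|Y|$ and
\[
|D(\varrho Y)|^2=\langle DY,D(\varrho^2Y)\rangle+|SY|^2 .
\]
Integrating and using Lemma~\ref{gap}, we get
\[
s^2\|\varrho Y\|^2_{L^2}\leq C\|\varrho W\|_{L^2}\|\varrho Y\|_{L^2}+Cb^2\|\varrho Y\|_{L^2}^2 .
\]
Take $b$ to be a small multiple of $s$. Balls of radius $\tau$ have volume at most $C\tau^{2n}$, so $\|\varrho\|_{L^2}\leq C_s$. It follows that $\|\varrho Y\|_{L^2}\leq C_s\|W\|_{C^0}$. The interior Schauder estimate on the unit ball around $o$ is uniform in $o$ and $r$, and it completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ricci}]
For a section $B$ of $E_{J_1}$, let $\theta(B)$ be the integral of $\dot\theta$ along the path $(J_1)_{\tau B}$, $\tau\in[0,1]$. By \eqref{mohsen},
\[
\rho_{(J_1)_B}=\rho_{J_1}+d\theta(B).
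\]
Here $\theta$ is a quasilinear differential operator of order one, with $\theta(0)=0$ and linearization $-\frac12D^*$. All derivatives of $J_1$ are bounded uniformly in $r$. Hence
\[
\theta(DY)=-\tfrac12D^*DY+\mathcal R(Y),
\]
where $\mathcal R(0)=0$ and, on a fixed ball of $C^{2,\alpha}$,
\[
\|\mathcal R(Y)-\mathcal R(Y')\|_{C^{0,\alpha}}\leq C\big(\|Y\|_{C^{2,\alpha}}+\|Y'\|_{C^{2,\alpha}}\big)\|Y-Y'\|_{C^{2,\alpha}} .
\]

Fix $s$ as in Lemma~\ref{gap}, and let $\eta$ be given by Lemma~\ref{error}. By Lemma~\ref{holder}, for small $r$ the map
\[
Y\longmapsto2(D^*D)^{-1}\big(\mathcal R(Y)-\eta\big)
\]
is a contraction of a ball of radius $C_sr$ in $C^{2,\alpha}$. Its fixed point solves the quasilinear elliptic system $\theta(DY)=\eta$, so it is smooth.

The structure $J:=(J_1)_{DY}$ satisfies $\rho_J=\rho_{J_1}+d\eta=\rho$, and $\|J-J_0\|_{C^0}\leq Cs+C_sr$. Choosing first $s$ and then $r$ small makes $J$ as close to $J_0$ as we wish.
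\end{proof}

\end{document}
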